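# An amenable totally disconnected locally compact group that is not elementary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compactly generated, second countable, totally disconnected locally compact group that is amenable and is not elementary in the sense of Wesolek. All its topologically simple subquotients are elementary. We also construct elementary groups of arbitrarily large countable decomposition rank. This settles three problems from the Caprace–Monod list, one of which is Kourovka Problem 19.70.

## 1. Introduction

We write *t.d.l.c.s.c.* for "totally disconnected, locally compact and second countable". Wesolek's class of *elementary* groups [W] is the smallest class of t.d.l.c.s.c. groups that contains the profinite and the discrete ones and is closed under extensions and increasing unions of open subgroups. An elementary group $G$ has a *decomposition rank* $\xi(G)$, which is a countable ordinal.

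Let $\mathscr S$ be the class of non-discrete, compactly generated, topologically simple t.d.l.c.s.c. groups. No group in $\mathscr S$ is elementary. A *subquotient* is a quotient of a closed subgroup by a closed normal subgroup. We consider three problems.

1. Must an amenable t.d.l.c.s.c. group be elementary? (Wesolek; [CM, Problem 9.6].)
2. Must a non-elementary t.d.l.c.s.c. group have a subquotient in $\mathscr S$? ([CM, Problem 9.2], [K, Problem 19.70].)
3. Are there elementary groups of arbitrarily large countable rank? ([W, §6], [CM, Problem 9.1].)

**Previous results.** To my knowledge the state of the art is as follows.

For Problem 1, all known amenable examples were elementary [R1, §1.1]. Caprace, Reid and Willis [CRW] proved that groups in $\mathscr S$ with non-trivial centraliser lattice are not amenable.

For Problem 2, Caprace and Wesolek [CW] proved a positive answer for Burger–Mozes universal groups. Reid [R1] proved it for a class containing the locally linear groups and the complete geometric Kac–Moody groups over finite fields.

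For Problem 3, Reid and Wesolek [RW] reached rank $\omega+2$. The record is due to Silva [S], who constructed compactly generated groups of rank $\omega^n+2$ for each finite $n$, and a group of rank $\omega^\omega+1$.

**New results.** The answers are no, no and yes.

**Theorem A.** *There is a compactly generated t.d.l.c.s.c. group $G$ such that*

1. *$G$ is amenable;*
2. *$G$ is not elementary;*
3. *every topologically simple subquotient of $G$ is elementary. In particular, $G$ has no subquotient in $\mathscr S$.*

**Theorem B.** *For every countable ordinal $\alpha$ there is a compactly generated amenable elementary group of rank $\alpha+2$.*

The rank of a non-trivial compactly generated elementary group always has the form $\alpha+2$, so Theorem B realises every possible value.

Section 8 gives examples for Problems 2 and 3 that are of type $F_\infty$ and act geometrically on CAT(0) cube complexes. It also answers a question of Reid on well-foundedness. We do not decide whether a group in $\mathscr S$ can be amenable, or whether a group of subexponential growth can be non-elementary.

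**Method and credit.** Our construction shares a feature with the generalised presentations of Castellano, Marchionna, Nucinkis and Santos Rego [CMNS]. They fix one open monomorphism $\varphi\colon\mathcal O\to U$, let every generator of an abstract group act on $U$ through that same $\varphi$, and obtain a group with prescribed open subgroup $U$.

We too fix one monomorphism, but with a twist: generators may also act by automorphisms of $U$. Our groups have the form $\langle U,a,N\rangle$. Here $a$ induces one fixed monomorphism defined on a subgroup of index 2 in $U$, and the countable group $N$ normalises $U$. The point is that the rank can be raised by changing only $N$, with no second monomorphism. The step can therefore be repeated transfinitely, and also along an infinite descending sequence. In Section 8 we remove the twist and obtain examples among the groups of [CMNS] themselves.

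We also use Hall's wreath powers [H], in a locally compact form which over $\mathbb Z$ is due to Reid and Wesolek [RW, §9]. The sparse function in Section 4 is the device of B. H. and H. Neumann [NN]; compare the results on elementary amenable discrete groups in [OO, WW]. Recursively defined generators and limits of marked groups go back to Grigorchuk [G].

## 2. Background

A continuous surjective homomorphism of t.d.l.c.s.c. groups is open. Amenability passes to closed subgroups, extensions and increasing unions. A locally compact group is amenable if it has a dense subgroup that is amenable as a discrete group.

Let $\operatorname{Res}(G)$ be the intersection of the open normal subgroups of $G$. We use the following results of Wesolek about t.d.l.c.s.c. groups.

* **(E1)** Quotients of elementary groups are elementary. So is any group with a continuous injective homomorphism to an elementary group. [W, Theorem 1.3]
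* **(E2)** If $H$ is elementary and $H\to G$ is a continuous injective homomorphism with dense normal image, then $G$ is elementary. [W, Theorem 1.4]
* **(E3)** The rank is a successor ordinal, and $\xi(1)=1$. It does not increase on passing to closed subgroups or quotients. For elementary $G\ne1$ we have $\xi(G)=\big(\sup_O\xi(\operatorname{Res}O)\big)+1$, where $O$ ranges over the compactly generated open subgroups. If $G$ is also compactly generated, then $\xi(G)=\xi(\operatorname{Res}G)+1$. [W, §4]
* **(E4)** Every $G$ has a smallest closed normal subgroup $\operatorname{Res}_{\mathscr E}(G)$ with elementary quotient. [W, Theorem 1.5]

## 3. Wreath powers

Let $X$ be a countable set with at least two points and with base point $o$. Give $\operatorname{Sym}(X)$ the topology of pointwise convergence. Let $V\le\operatorname{Sym}(X)$ be a compact subgroup fixing $o$, and let $\mathcal N(V)$ be the group of permutations that fix $o$ and normalise $V$.

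A *$V$-group* is a subgroup $G\le\operatorname{Sym}(X)$ that contains $V$ with countable index and commensurates it, meaning that $V\cap gVg^{-1}$ is open in $V$ for all $g\in G$. We give $G$ the unique group topology in which the compact group $V$ is open. Then $G$ is t.d.l.c.s.c. The group generated by $V$ and countably many elements of its commensurator is a $V$-group.

### Sections

Let $I$ be a non-empty countable totally ordered set. Let $X^{(I)}$ be the set of functions $\eta\colon I\to X$ equal to $o$ at all but finitely many places. Its base point is the constant function $o$. The *leading index* of $\eta\neq o$ is the largest $i$ with $\eta(i)\ne o$.

An *isometry* is a permutation of $X^{(I)}$ that preserves $d(\eta,\zeta)=\max\{i:\eta(i)\ne\zeta(i)\}$ for $\eta\neq\zeta$. A *vertex of level $i$* is a class of the relation "$\eta(j)=\zeta(j)$ for all $j>i$". Let $T_i$ be the set of these vertices and put $T=\bigsqcup_iT_i$. The *spine vertex* $o_i\in T_i$ is the class of $o$.

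An isometry $g$ permutes each $T_i$. Its *section* $g|_v\in\operatorname{Sym}(X)$ at $v\in T_i$ is defined by
$$(g\eta)(i)=g|_v(\eta(i))\qquad(\eta\in v).\tag{1}$$
The sections determine $g$, and
$$(gg')|_v=g|_{g'v}\,g'|_v,\qquad (gug^{-1})|_{gv}=g|_{uv}\,u|_v\,(g|_v)^{-1}.\tag{2}$$
In particular $g\mapsto g|_v$ is a homomorphism on the stabiliser of $v$.

For $g\in\operatorname{Sym}(X)$, let $[g]_v$ be the isometry with section $g$ at $v$ and trivial sections elsewhere. Put $[g]_i=[g]_{o_i}$. Thus $[g]_i$ applies $g$ to coordinate $i$ if all higher coordinates equal $o$, and does nothing otherwise.

Let $I'$ be an initial segment of $I$. In any group of isometries, the elements with trivial sections at all levels outside $I'$ form a normal subgroup, namely the kernel of the action on $X^{(I\setminus I')}$. We call it the *level kernel* of $I'$.

### The compact group and spine elements

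Every family $(u_v)\in V^T$ is the family of sections of an isometry. Indeed, the map defined by (1) preserves $d$, so it is injective. It maps each finite set $\prod_iV\eta(i)$ into itself, so it is bijective.

These isometries form a group $V^{\wr I}$ fixing $o$. The bijection $V^T\to V^{\wr I}$ is continuous, so it is a homeomorphism and $V^{\wr I}$ is compact.

Given $n_i\in\mathcal N(V)$ for $i\in I$, the associated *spine element* $n$ has section $n_i$ at $o_i$ and trivial sections off the spine. It changes only the leading coordinate of each $\eta\ne o$. Spine elements multiply coordinatewise.

Every $u\in V^{\wr I}$ fixes the spine vertices, so $n|_{uv}=n|_v$ for all $v$. By (2), **spine elements lie in $\mathcal N(V^{\wr I})$.**

### The locally compact wreath power

For a $V$-group $G$, let $W_I(G)$ be the group of isometries with all sections in $G$ and all but finitely many sections in $V$.

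**Lemma 3.1.** *$W_I(G)$ is a $V^{\wr I}$-group. If $G$ is elementary and amenable, then so is $W_I(G)$.*

*Proof.* Let $w\in W_I(G)$, and let $F$ be the finite set of vertices $v$ with $w|_v\notin V$. Suppose $u\in V^{\wr I}$ fixes each $v\in F$ and satisfies $u|_v\in(w|_v)^{-1}Vw|_v$ there. These are open conditions, and (2) gives $wuw^{-1}\in V^{\wr I}$. So $V^{\wr I}$ is commensurated. The coset $V^{\wr I}w$ is determined by the family of cosets $(Vw|_v)_v$, so the index is countable.

For finite $J=\{j_1<\dots<j_m\}\subseteq I$, let $W^J$ be the open subgroup of elements whose sections at levels outside $J$ lie in $V$. Then $W_I(G)$ is an increasing union of such subgroups, so it suffices to treat $W^J$. Consider its level kernels for the initial segments
$$\emptyset\subseteq I_{<j_1}\subseteq I_{\le j_1}\subseteq I_{<j_2}\subseteq\dots\subseteq I_{\le j_m}\subseteq I.$$
They are closed. Let $K\le K'$ be consecutive ones, belonging to segments $Y\subseteq Y'$.

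Suppose $Y'\setminus Y$ misses $J$. Then every element of $K'$ has the same sections outside $Y$ as an element of $K'\cap V^{\wr I}$. So $K'/K$ is compact.

Otherwise $Y'\setminus Y=\{j\}$ with $j\in J$. Taking sections at level $j$ identifies $K'/K$ with the increasing union of the open subgroups $G^F\times V^{T_j\setminus F}$, for finite $F\subseteq T_j$.

In both cases $K'/K$ is elementary and amenable. ∎

In any $V^{\wr I}$-group whose sections lie in $G$, the section map from a vertex stabiliser to $G$ is continuous, because it is continuous on the stabiliser in $V^{\wr I}$.

### Shift and associativity

For $I=\mathbb Z$ define the *shift* $t$ by $(t\eta)(i)=\eta(i-1)$. It lies in $\mathcal N(V^{\wr\mathbb Z})$, normalises $W_{\mathbb Z}(G)$, and satisfies $t[g]_it^{-1}=[g]_{i+1}$.

For an isometry $w$, put $(t^jw)|_v=w|_v$ and $h(t^jw)=j$. Then (2) still holds. The *height* $h$ is a homomorphism, and $g$ maps $T_i$ to $T_{i+h(g)}$.

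If $\Lambda$ is another countable ordered set, order $I\times\Lambda$ lexicographically, comparing the $I$-coordinate first. A vertex of level $(i,\lambda)$ amounts to a vertex of level $i$ together with a vertex of level $\lambda$. Formula (1) gives identifications
$$X^{(I\times\Lambda)}=(X^{(\Lambda)})^{(I)},\qquad V^{\wr(I\times\Lambda)}=(V^{\wr\Lambda})^{\wr I},\qquad[g]_{(i,\lambda)}=[[g]_\lambda]_i.\tag{3}$$

### The fixed monomorphism

Take $X=\mathbb F_3$, $o=0$ and $V=\{\pm1\}$. For a countable ordered abelian group $\Lambda$ put
$$\Omega_\Lambda=\mathbb F_3^{(\Lambda)},\qquad U_\Lambda=\{\pm1\}^{\wr\Lambda},\qquad a_\lambda=[x\mapsto x+1]_\lambda,\qquad s_\lambda=[x\mapsto-x]_\lambda.$$
Write $a=a_0$ and $s=s_0$. Then $s\in U_\Lambda$, and $a$ moves the base point. Also $\langle a,s\rangle\cong\operatorname{Sym}(3)$, with $a=sas^{-1}a^{-1}$. Each $a_\lambda$ commensurates $U_\Lambda$ by Lemma 3.1.

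The group $\langle U_\Lambda,a\rangle$ fixes $o_0$, and its sections at all other vertices are $\pm1$. So the kernel $U_\Lambda^+$ of its section map at $o_0$ is a subgroup of index 2 in $U_\Lambda$. Hence **$\langle U_\Lambda,a\rangle$ is compact and $a$ normalises $U_\Lambda^+$.** Conjugation by $a$ on $U_\Lambda^+$ is the monomorphism mentioned in the introduction.

## 4. Raising the rank

**Lemma 4.1.** *Let $G=\langle V,a,n_i\ (i\in\mathbb Z)\rangle$ be a $V$-group. Assume that*

* *$ao\ne o$, and $a=sas^{-1}a^{-1}$ for some $s\in V$;*
* *$n_i\in\mathcal N(V)$ for all $i$, and no two consecutive $n_i$ are non-trivial.*

*Let $f$ be the spine element with sections $n_i$, and let*
$$P=\langle V^{\wr\mathbb Z},[a]_0,t,f\rangle.$$
*Then $P$ is a compactly generated $V^{\wr\mathbb Z}$-group, and $G$ is a subquotient of $\operatorname{Res}(P)$. In particular, if $P$ is elementary, then $G$ is elementary and $\xi(G)<\xi(P)$.*

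*Proof.* The first assertion follows from Section 3. Let $R=\operatorname{Res}(P)$. All sections of elements of $P$ lie in $G$. We show that the section map $\sigma$ from the stabiliser $R_{o_0}$ to $G$ is onto.

Let $u\in V$. The conjugates $[u]_i=t^i[u]_0t^{-i}$ tend to $1$ in $V^{\wr\mathbb Z}$ as $i\to\infty$. So every open normal subgroup of $P$ contains $[u]_0$. Thus $[V]_0\le R$. The relation $a=sas^{-1}a^{-1}$ then gives $[a]_0\in R$. So the image of $\sigma$ contains $V$ and $a$.

Suppose $n_i\ne1$. Put $b=[a]_1\in R$ and $g=t^{-i}ft^i$. Then $g$ is a spine element with $g|_{o_0}=n_i$ and $g|_{o_1}=n_{i+1}=1$. Every point of the vertex $b^{-1}o_0$ has leading index 1, so it is fixed by $g$. Hence $bg^{-1}b^{-1}$ fixes every point of $o_0$. The commutator $gbg^{-1}b^{-1}\in R$ therefore fixes the vertex $o_0$ and has section $n_i$ there.

So $\sigma$ is onto. The last assertion follows from (E1) and (E3). ∎

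### Proof of Theorem B

For countable ordinals $\beta\le\alpha$, let $\Lambda_{[\beta,\alpha)}$ be the group of finitely supported functions $[\beta,\alpha)\to\mathbb Z$. Order it by comparing two functions at the largest place where they differ. Put $\Lambda_\alpha=\Lambda_{[0,\alpha)}$, and write $\Omega_\alpha,U_\alpha$ for $\Omega_{\Lambda_\alpha},U_{\Lambda_\alpha}$.

We have $\Lambda_\alpha=\Lambda_{[\beta,\alpha)}\times\Lambda_\beta$ lexicographically. By (3), the maps $g\mapsto[g]_0$ form a compatible system of embeddings
$$\iota\colon\operatorname{Sym}(\Omega_\beta)\to\operatorname{Sym}(\Omega_\alpha).$$
They send $a$ to $a$, $U_\beta$ into $U_\alpha$, and $\mathcal N(U_\beta)$ into $\mathcal N(U_\alpha)$.

We construct countable groups $N_\alpha\le\mathcal N(U_\alpha)$, with $\iota(N_\beta)\le N_\alpha$ for $\beta<\alpha$, such that
$$L_\alpha=\langle U_\alpha,a,N_\alpha\rangle\ \text{ is elementary and amenable, and }\ \xi(L_\alpha)>\alpha.$$
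Start with $N_0=1$, so that $L_0=\operatorname{Sym}(3)$.

*Limit step.* Put $N_\alpha=\bigcup_{\beta<\alpha}\iota(N_\beta)$. Then $L_\alpha$ is the increasing union of its open subgroups $\langle U_\alpha,\iota(L_\beta)\rangle$. Each of these is open in $W_{\Lambda_{[\beta,\alpha)}}(L_\beta)$, so it is elementary and amenable by Lemma 3.1. Hence so is $L_\alpha$.

The section map at $o_0$ shows that $L_\beta$ is a subquotient of $L_\alpha$. So $\xi(L_\alpha)\ge\alpha$. The inequality is strict because ranks are successor ordinals.

*Successor step.* Here $\Omega_{\alpha+1}=\Omega_\alpha^{(\mathbb Z)}$. List $N_\alpha$ as $g_1,g_2,\dots$, allowing repetitions. Let $f$ be the spine element with section $g_j$ at level $2^j$ for $j\ge1$, and trivial sections elsewhere. Put $N_{\alpha+1}=\langle\iota(N_\alpha),t,f\rangle$ and $W=W_{\mathbb Z}(L_\alpha)$.

We claim that $f$ normalises $W$. An element $w\in W$ fixes $o_i$ for all large $i$, because $wo$ has finite support. Since $f$ has non-trivial sections only at spine vertices of positive level, $f|_{wv}=f|_v$ for all but finitely many $v$. By (2), all sections of $fwf^{-1}$ lie in $L_\alpha$, and all but finitely many lie in $U_\alpha$. The same argument applies to $f^{-1}$, which proves the claim.

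For $c\ne0$ the equation $2^j-2^{j'}=c$ has finitely many solutions. So the commutator of any two elements $t^ift^{-i}$ has finitely many non-trivial sections, and lies in $W$. Hence $\langle W,t,f\rangle/W$ is a discrete metabelian group. By Lemma 3.1, $\langle W,t,f\rangle$ is elementary and amenable. So is its open subgroup $L_{\alpha+1}$.

Lemma 4.1 applies to $G=L_\alpha$ and the open subgroup
$$P_\alpha=\langle U_{\alpha+1},a,t,f\rangle\le L_{\alpha+1}.$$
It gives $\xi(L_{\alpha+1})\ge\xi(P_\alpha)>\xi(L_\alpha)\geq\alpha+1$. This completes the induction.

*Exact values* (compare [R2, §4.5]). We have $\xi(P_\alpha)\ge\alpha+2$. Among the compactly generated closed subgroups of $P_\alpha$ of rank at least $\alpha+2$, choose $H$ of least rank. Suppose $\xi(H)>\alpha+2$. Then $\xi(\operatorname{Res}H)\ge\alpha+2$. By (E3), $\operatorname{Res}H$ has a compactly generated open subgroup $O$ with
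$$\alpha+2\le\xi(O)\le\xi(\operatorname{Res}H)<\xi(H),$$
a contradiction. So $\xi(H)=\alpha+2$, and $H$ is amenable. ∎

## 5. The non-elementary groups

Let $\Lambda$ be the group of finitely supported integer sequences $\lambda=(\lambda_0,\lambda_1,\dots)$. Order it by comparing two sequences at the *first* place where they differ. Then $\Lambda=\mathbb Z\times\Lambda$ lexicographically. Put $\Omega=\Omega_\Lambda$ and $U=U_\Lambda$. By (3),
$$\Omega=\Omega^{(\mathbb Z)},\qquad U=U^{\wr\mathbb Z},\qquad[a_\lambda]_i=a_{(i,\lambda)},\qquad[s_\lambda]_i=s_{(i,\lambda)}.$$
In particular $a=[a]_0$ and $s=[s]_0$. Unless stated otherwise, vertices, sections and the shift $t$ now refer to the decomposition $\Omega=\Omega^{(\mathbb Z)}$. So sections lie in $\operatorname{Sym}(\Omega)$.

Let $\mathbf k=(k_0,k_1,\dots)$ be a sequence of positive integers. We define $f_n\in\mathcal N(U)$ satisfying
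$$f_n=[f_{n+1}]_{k_n}\,[t]_{-k_n}\qquad(n\ge0).\tag{4}$$
Put $\tau_{n,n}=[t]_{-k_n}$, and $\tau_{n,m}=[\tau_{n+1,m}]_{k_n}$ for $m>n$. These are spine elements, so they lie in $\mathcal N(U)$.

The element $\tau_{n,m}$ moves only points of $\mathbb F_3^{(\Lambda)}$ whose leading index in $\Lambda$ begins with $(k_n,\dots,k_{m-1},-k_m)$. For fixed $n$ these sets of points are pairwise disjoint. So the product $f_n=\prod_{m\ge n}\tau_{n,m}$ converges in $\operatorname{Sym}(\Omega)$ and satisfies (4). It lies in $\mathcal N(U)$, because the normaliser of a closed subgroup is closed.

Define the compactly generated $U$-groups
$$G_n=G_n(\mathbf k)=\langle U,a,t,f_n\rangle\le W_{\mathbb Z}(G_{n+1})\rtimes\langle t\rangle .$$

**Proposition 5.1.** *For every $\mathbf k$, the group $G_0(\mathbf k)$ is not elementary.*

*Proof.* By (4), Lemma 4.1 applies with $G=G_{n+1}$ and $P=G_n$. If $G_0$ were elementary, then every $G_n$ would be elementary, with $\xi(G_0)>\xi(G_1)>\cdots$. Ordinals admit no such sequence. ∎

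## 6. Amenability

We show that $G_0(\mathbf k)$ is amenable when $\mathbf k$ grows fast enough. Until Proposition 6.3, all groups are regarded as discrete.

Fix a non-principal ultrafilter on $\mathbb N$. Let $\Omega^*$ and $\Sigma$ be the ultrapowers of $\Omega$ and $\operatorname{Sym}(\Omega)$. Then $\Sigma$ acts faithfully on $\Omega^*$ and contains $\operatorname{Sym}(\Omega)$ diagonally. The maps $[\,\cdot\,]_i$ extend coordinatewise to endomorphisms of $\Sigma$.

**Lemma 6.1.** *If $H\le\Sigma$ is amenable, then so is $\langle t,\ [H]_i\ (i\in\mathbb Z)\rangle\le\Sigma$.*

*Proof.* Let $B_r=\langle[H]_i:|i|\le r\rangle$. Since $t$ normalises $\bigcup_rB_r$, it suffices to show that each $B_r$ is amenable.

Consider $\Theta_r=\langle[\operatorname{Sym}(\Omega)]_i:|i|\le r\rangle\le\operatorname{Sym}(\Omega)$. It fixes every point outside the vertex $o_r$. On $o_r$ it changes only the coordinates in $[-r,r]$, in a way that depends only on those coordinates. So $\Theta_r$ acts faithfully on $\Omega^{[-r,r]}$. Its ultrapower contains $B_r$ and acts faithfully on $(\Omega^*)^{[-r,r]}$.

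In this action, $[g]_i$ applies $g\in\Sigma$ to coordinate $i$ if all higher coordinates equal $o$, and does nothing otherwise. By (2), which does not need a countable alphabet, each element of $B_r$ acts as an isometry with all sections in $H$ and finitely many non-trivial sections. So the level kernels form a finite normal series of $B_r$ whose factors embed in direct sums of copies of $H$. ∎

Define
$$D_m=\langle a_\lambda,s_\lambda:\ \lambda_l=0\text{ for all }l\ge m\rangle.$$
Then $D_0=\langle a,s\rangle$ and $D_{m+1}=\langle[D_m]_i:i\in\mathbb Z\rangle$. Let $E_m$ be the finite set of those listed generators of $D_m$ for which $|\lambda_l|\le m$ for all $l$. The sets $E_m$ increase, and their union contains every $a_\lambda$ and $s_\lambda$.

**Lemma 6.2.** *Given $m\ge0$ and $k_0,\dots,k_{m-1}$, there is an integer $\kappa$ with the following property. For every sequence $\mathbf k$ with these initial terms and with $k_m\ge\kappa$, the group $\langle E_m,t,f_0\rangle$ has a finite non-empty subset $\Phi$ such that*
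$$|x\Phi\setminus\Phi|\le2^{-m}|\Phi|\quad\text{for all }x\in E_m\cup\{t,f_0\}.\tag{5}$$

The bound $\kappa$ does not depend on $k_{m+1},k_{m+2},\dots$.

*Proof.* Suppose not. Choose sequences $\mathbf k^{(j)}$, $j\in\mathbb N$, with the given initial terms and $k_m^{(j)}\ge j$, for which no such $\Phi$ exists. Let $f_n^{(j)}$ be the corresponding elements, and let $f_n^*\in\Sigma$ be the class of $(f_n^{(j)})_j$. For $0\le n\le m$ put
$$\Gamma_n=\langle D_{m-n},t,f_n^*\rangle\le\Sigma.$$

*The group $\Gamma_m$ is amenable.* Let $C_r$ be generated by the elements $t^ixt^{-i}$ with $|i|\le r$ and $x\in\{a,s,f_m^*\}$. In coordinate $j$, with $k=k_m^{(j)}$, these generators are
$$[a]_i,\qquad[s]_i,\qquad[f_{m+1}^{(j)}]_{k+i}\,[t]_{-k+i}.$$
If $j>2r$, the intervals $[-r,r]$, $k+[-r,r]$ and $-k+[-r,r]$ are disjoint. At the levels in these intervals, the group generated in coordinate $j$ has sections in $\langle a,s\rangle$, $\langle f_{m+1}^{(j)}\rangle$ and $\langle t\rangle$ respectively. At all other levels its sections are trivial.

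These three groups are metabelian. The level kernels therefore show that the group in coordinate $j$ is soluble of derived length at most $6(2r+1)$. The bound is independent of $j>2r$, so $C_r$ is soluble. Since $\bigcup_rC_r$ is normal in $\Gamma_m$ with cyclic quotient, $\Gamma_m$ is amenable.

*The group $\Gamma_0$ is amenable.* For $n<m$, the term $k_n$ does not depend on $j$, so (4) gives $f_n^*=[f_{n+1}^*]_{k_n}[t]_{-k_n}$. Hence
$$\Gamma_n\le\langle t,\ [\Gamma_{n+1}]_i\ (i\in\mathbb Z)\rangle.$$
Apply Lemma 6.1 for $n=m-1,\dots,0$.

By Følner's criterion, the subgroup $\langle E_m,t,f_0^*\rangle$ of $\Gamma_0$ contains a set satisfying (5), with $f_0^*$ in place of $f_0$. Represent its elements by words $w_1,\dots,w_q$. Then (5) is witnessed by finitely many conditions of the forms $w_p\ne w_{p'}$ and $xw_p=w_{p'}$. They hold simultaneously in some coordinate $j$. This contradicts the choice of $\mathbf k^{(j)}$. ∎

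**Proposition 6.3.** *There is a sequence $\mathbf k$ tending to infinity for which $G_0(\mathbf k)$ is amenable.*

*Proof.* Choose the terms successively, with $k_m>m$ and $k_m$ at least the bound from Lemma 6.2. The sets in (5) then form a Følner sequence for the countable group
$$\Gamma=\langle t,\ f_0,\ a_\lambda,\ s_\lambda\ (\lambda\in\Lambda)\rangle.$$
So $\Gamma$ is amenable.

We claim that $\Gamma\cap U$ is dense in $U$. For this we use the vertices of $\mathbb F_3^{(\Lambda)}$. Let $v$ be a vertex of level $\lambda$. Suppose its prescribed non-zero coordinates are $c_1,\dots,c_l$, at places $\mu_1<\dots<\mu_l$. The element $w=a_{\mu_l}^{c_l}\cdots a_{\mu_1}^{c_1}$ maps $o_\lambda$ to $v$ and has trivial sections at all levels $\le\lambda$. By (2), $ws_\lambda w^{-1}=[-1]_v$.

Every element of $U$ with finitely many non-trivial sections is a product of elements $[-1]_v$, with lower levels applied first. Such elements are dense in $U$, which proves the claim.

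Thus $\Gamma$ is dense in the $U$-group $\langle U,\Gamma\rangle$, which is therefore amenable. So is its open subgroup $G_0$. ∎

## 7. Simple subquotients

**Theorem 7.1.** *Suppose $\mathbf k$ is unbounded. Let $M$ and $S$ be t.d.l.c.s.c. groups, with $S$ topologically simple. Let $\rho\colon M\to G_0(\mathbf k)$ and $\pi\colon M\to S$ be continuous homomorphisms, with $\pi$ surjective and $\ker\rho\le\ker\pi$. Then $S$ is elementary.*

We first show that a non-elementary simple subquotient passes from $G_n$ to $G_{n+1}$ through a section map on a subgroup of finite index. We then show that repeated section maps separate $a$ from the other generators.

### Small subgroups

Let $\pi\colon M\to S$ be a continuous surjective homomorphism of t.d.l.c.s.c. groups, with $S$ topologically simple and not elementary. Then $S$ is neither discrete nor abelian.

Call a closed subgroup $B\le M$ *small* if $B/(B\cap\ker\pi)$ is elementary. By (E1), $B$ is small whenever it has a continuous homomorphism to an elementary group with kernel inside $\ker\pi$. Closed subgroups of small groups are small. An open subgroup $B$ is small exactly when $\pi(B)$ is elementary.

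**Lemma 7.2.**

1. *An open subgroup of $M$ that is normal or has finite index maps onto $S$.*
2. *$M$ has a compactly generated open subgroup that is not small.*
3. *Let $O$ be any such subgroup, and let $A\trianglelefteq M$ be closed. If $A\cap O$ is small, then $\pi(A)=1$.*
4. *Let $A\le M$ have dense image in $S$, and let $B_1,\dots,B_l\trianglelefteq A$. If $\pi(B_1\cap\dots\cap B_l)=1$, then $\pi(B_j)=1$ for some $j$.*

*Proof.* (1) The image contains an open normal subgroup of the non-discrete group $S$.

(2) Otherwise $S$ would be an increasing union of elementary open subgroups.

(3) Suppose $\pi(A)\ne1$, so that $\pi(A)$ is dense. Put $P=\pi(O)$, and let $L$ be the closure of $\pi(A\cap O)$. Then $L\trianglelefteq P$, and $L$ is elementary by (E2).

The subgroup $\pi(A)\cap P$ is dense and normal in $P$. Its image in $P/L$ is countable, since $A\cap O$ has countable index in $A$. Give this image the discrete topology and apply (E2) again. It follows that $P/L$ is elementary. So $P$ is elementary, a contradiction.

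(4) For $B\trianglelefteq A$, the closure of $\pi(B)$ is normal in $S$. So $\pi(B)$ is trivial or dense. If $B,B'\trianglelefteq A$ both have dense image, then $\pi(B\cap B')\supseteq[\pi(B),\pi(B')]\ne1$, because $S$ is not abelian. Now use induction on $l$. ∎

### Descent

**Lemma 7.3.** *Let $\pi\colon M\to S$ be as above. Let $\rho\colon M\to G_n$ be a continuous homomorphism with $\ker\rho\le\ker\pi$, and let $M$ act on $T$ through $\rho$. Then $h\circ\rho=0$. Moreover there is a vertex $x$ whose stabiliser $M_x$ has finite index in $M$, and for which*
$$\rho'\colon M_x\to G_{n+1},\qquad\rho'(g)=\rho(g)|_x,$$
*satisfies $\ker\rho'\le\ker\pi$.*

*Proof.* Write $g|_v$ for $\rho(g)|_v$.

*Step 1: the height vanishes.* The open normal subgroup $M^0=\ker(h\rho)$ maps onto $S$. Let $A_i$ be the pointwise stabiliser of $T_i$ in $M$. It consists of the elements of $M^0$ with trivial sections at all levels above $i$. The $A_i$ are closed and normal in $M^0$, they increase with $i$, and
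$$gA_ig^{-1}=A_{i+h\rho(g)}\qquad(g\in M).\tag{6}$$

Let $O\le M^0$ be compactly generated, open and not small. It is generated by a compact open subgroup mapping into $U$ together with finitely many further elements. So there is $r\ge0$ such that all sections of elements of $O$ at levels outside $[-r,r]$ lie in $U$.

Thus $\rho$ maps $A_{-r-1}\cap O$ into $U^{\wr\mathbb Z}=U$. So this group is small, and $\pi(A_{-r-1})=1$ by Lemma 7.2(3).

On the other hand, the image of $O$ in $\operatorname{Sym}(T_r)$ lies in the image of $U$, which is profinite. The kernel of this action is $O\cap A_r$. Since $O$ is not small, $\pi(A_r)\ne1$.

So there is a least $i$ with $\pi(A_i)\ne1$. By (6), $h\rho=0$. Put $A=A_i$. It is normal in $M$ and has dense image in $S$.

*Step 2: choosing the vertex.* For $y\in T_i$, let $K_y$ be the kernel of the homomorphism $A\to G_{n+1}$, $g\mapsto g|_y$. Then $\bigcap_yK_y=A_{i-1}$. By (2), $gK_yg^{-1}=K_{gy}$ for $g\in M$.

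Let $C\le M$ be a compact open subgroup with $\rho(C)\le U$. The open subgroup $M'=AC$ has open dense image, so it maps onto $S$. By Lemma 7.2(2), there are $b_1,\dots,b_l\in A$ such that $O'=\langle C,b_1,\dots,b_l\rangle$ is not small.

Choose a finite non-empty $U$-invariant set $F\subseteq T_i$ such that $b_j|_y\in U$ for all $j$ and all $y\in T_i\setminus F$. Then $M'$ preserves $F$, and (2) gives
$$g|_y\in U\qquad(g\in O',\ y\in T_i\setminus F).\tag{7}$$

The group $K_F=\bigcap_{y\in F}K_y$ is closed and normal in $M'$. By (7), taking sections defines a continuous homomorphism
$$K_F\cap O'\to U^{T_i\setminus F}.$$
Its kernel lies in $A_{i-1}\le\ker\pi$. So $K_F\cap O'$ is small, and Lemma 7.2(3), applied to $M'$, gives $\pi(K_F)=1$. By Lemma 7.2(4), $\pi(K_x)=1$ for some $x\in F$.

*Step 3: the orbit of $x$ is finite.* Let $y\in Mx$. Then $\pi(K_y)=1$. Suppose $y\notin F$. By (7), the section at $y$ maps $A\cap O'$ into $U$, with kernel inside $\ker\pi$. So $A\cap O'$ is small, and Lemma 7.2(3) gives $\pi(A)=1$, which is false. Hence $Mx\subseteq F$.

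Finally, $A$ and $\ker\rho'$ are normal in $M_x$, and their intersection is $K_x$. Since $\pi(A)\ne1$, Lemma 7.2(4) gives $\pi(\ker\rho')=1$. ∎

### Diagrams

A *diagram over $G_n$* is a connected directed graph $\Delta$, of any cardinality, with a base point $p_0$. Each edge is labelled either by an element of $U$ or by one of the letters $a,t,f$. Only finitely many edges carry letters. The letter $f$ stands for $f_n$.

A path may traverse edges in either direction. If it crosses edges labelled $g_1,\dots,g_l$ in this order, with signs $\epsilon_1,\dots,\epsilon_l$, its *value* is $g_l^{\epsilon_l}\cdots g_1^{\epsilon_1}$. Let $H(\Delta)\le G_n$ be the group of values of closed paths at $p_0$. Let $\#_t\Delta$ and $\#_f\Delta$ count the edges labelled $t$ and $f$.

**Lemma 7.4.** *Let $\Delta$ be a diagram over $G_n$ and let $x\in T$. There is a diagram $\Delta'$ over $G_{n+1}$ such that:*

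1. *$H(\Delta')=\{g|_x:\ g\in H(\Delta),\ gx=x\}$;*
2. *$\#_f\Delta'\le\#_f\Delta$ and $\#_t\Delta'\le\#_f\Delta$;*
3. *if $h$ vanishes on $H(\Delta)$ and $k_n>\#_t\Delta$, then $H(\Delta')$ lies in $\langle U,a\rangle$ or in $\langle U,t,f_{n+1}\rangle$.*

*Proof.* Form a covering graph of $\Delta$ whose points are the pairs $(p,y)$, where $p$ is a point of $\Delta$ and $y\in T$. An edge $p\to q$ labelled $g$ lifts to edges $(p,y)\to(q,gy)$ labelled $g|_y$. Let $\Delta'$ be the component of $(p_0,x)$. The lifted labels are as follows.

* Lifts of an edge labelled in $U$ have labels in $U$.
* Lifts of a $t$-edge have label $1\in U$.
* An $a$-edge has one lift labelled $a$, starting at $y=o_0$. Its other lifts have label $1$.
* By (4), an $f$-edge has one lift labelled $f$, starting at $y=o_{k_n}$, and one labelled $t$, starting at $y=o_{-k_n}$. Its other lifts have label $1$.

So $\Delta'$ is a diagram, and assertion 2 holds.

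Take a closed path at $p_0$ with value $g$. Its lift from $(p_0,x)$ ends at $(p_0,gx)$ and has value $g|_x$, by equation (2). This proves assertion 1.

For assertion 3, note that every closed path in $\Delta$ has a value of height 0. So the height of the value of a path depends only on its endpoints. It can be computed along a simple path, so its absolute value is at most $\#_t\Delta$.

Hence, for any two points $(p,y)$ and $(q,z)$ of $\Delta'$, the levels of $y$ and $z$ differ by less than $k_n$. An $a$-edge of $\Delta'$ starts at level 0, while a $t$-edge or $f$-edge starts at level $\pm k_n$. So $\Delta'$ cannot contain both kinds. ∎

### Proof of Theorem 7.1

Suppose $S$ is not elementary. Let $O\le M$ be compactly generated, open and not small. The group $\rho(O)$ is generated by a subset of $U$ and finitely many words in $U\cup\{a,t,f_0\}^{\pm1}$. So $\rho(O)=H(\Delta_0)$, where $\Delta_0$ is a bouquet of circles spelling these generators. Let $\ell$ be the number of edges of $\Delta_0$ that carry letters.

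Start with $(M_0,\rho_0)=(M,\rho)$ and apply Lemma 7.3 repeatedly. We obtain vertices $x_n$, open subgroups $M_{n+1}=(M_n)_{x_n}$ of finite index, and continuous homomorphisms $\rho_n\colon M_n\to G_n$. They satisfy
$$\pi(M_n)=S,\qquad\ker\rho_n\le\ker\pi,\qquad h\rho_n=0,\qquad\rho_{n+1}(g)=\rho_n(g)|_{x_n}.$$

Put $O_n=O\cap M_n$. Lemma 7.4 gives diagrams $\Delta_n$ with $H(\Delta_n)=\rho_n(O_n)$ and with $\#_f\Delta_n,\#_t\Delta_n\le\ell$ for all $n$.

Choose $n$ with $k_n>\ell$. Then $\rho_{n+1}(O_{n+1})$ lies in $\langle U,a\rangle$ or in $\langle U,t,f_{n+1}\rangle$. The first group is compact. The second has $U$ as an open normal subgroup. Both are elementary, so $O_{n+1}$ is small.

Thus $\pi(O)$ has an elementary open subgroup of finite index. Passing to its normal core shows that $\pi(O)$ is elementary. This contradicts the choice of $O$. ∎

### Proof of Theorem A

Let $G=G_0(\mathbf k)$, with $\mathbf k$ as in Proposition 6.3. Then $G$ is compactly generated and amenable. It is not elementary by Proposition 5.1. Part 3 is Theorem 7.1, with $\rho$ the inclusion of a closed subgroup. ∎

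Parts 2 and 3 need only that $\mathbf k$ is unbounded. So $k_n=n+1$ already gives an explicit counterexample for Problem 2.

## 8. Consequences

### Generalised presentations

Let $\varphi\colon\mathcal O\to U'$ be a continuous open monomorphism, where $\mathcal O$ is open in a profinite group $U'$. Call a presentation $\langle Y\mid R\rangle$ *balanced* if $Y$ is finite and non-empty and every relator has total exponent sum zero. Following [CMNS, §3], put
$$G_\varphi=\big\langle U',Y\ \big|\ R,\ \ yuy^{-1}=\varphi(u)\ \ (y\in Y,\ u\in\mathcal O)\big\rangle.$$
This is a topological group containing $U'$ as an open subgroup.

Suppose $\varphi(\mathcal O)=\mathcal O$ and $\langle Y\mid R\rangle$ is the right-angled Artin presentation of a finite graph with clique number $d$. By [CMNS, §§5–6], $G_\varphi$ then acts geometrically on a $d$-dimensional CAT(0) cube complex, is of type $F_\infty$, and has rational discrete cohomological dimension $d$.

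**Theorem C.** *There are a second countable profinite group $U'$, an open subgroup $\mathcal O$ of index 6, and a topological automorphism $\varphi$ of $\mathcal O$ with the following property. For every balanced presentation, $G_\varphi$ is not elementary, and all its topologically simple subquotients are elementary.*

*For each countable ordinal $\alpha$, one can instead choose $(U',\mathcal O,\varphi)$ so that every such $G_\varphi$ is elementary of rank greater than $\alpha$.*

In particular, both kinds of example exist with type $F_\infty$ and with any prescribed rational discrete cohomological dimension $d\ge1$.

*Proof.* For the first statement let $G=G_0(\mathbf k)$ with $\mathbf k$ unbounded. For the second let $G=P_\alpha$. In both cases $G=\langle U,a,t,f\rangle$ for a compact open subgroup $U$. The elements $t$ and $f$ normalise $U$, and $a$ normalises an open subgroup $U^+$ of index 2 in $U$.

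Let $C_3$ permute the factors of $G^3$ cyclically. Inside $G^3\rtimes C_3$ put
$$U'=U^3\rtimes C_3,\qquad\mathcal O=U^+\times U\times U,\qquad g=(a,t,f).$$
Let $\varphi$ be conjugation by $g$ on $\mathcal O$.

Since the relators have exponent sum zero, there is a continuous homomorphism $\theta\colon G_\varphi\to G^3\rtimes C_3$ that is the identity on $U'$ and sends each $y\in Y$ to $g$. Its kernel is discrete, and its image is the open subgroup $Q=\langle U',g\rangle$. The group $Q\cap G^3$ contains $U^3$ and the three cyclic permutations of $g$, so it projects onto $G$.

Therefore $G_\varphi$ is elementary if and only if $G$ is, and in that case $\xi(G_\varphi)\ge\xi(G)$.

It remains to treat simple subquotients when $G=G_0(\mathbf k)$. Suppose a closed subgroup $M\le G_\varphi$ has a non-elementary topologically simple quotient $\pi\colon M\to S$. By Lemma 7.2(1) we may assume $\theta(M)\le G^3$. By Lemma 7.2(3), $\pi$ kills the discrete group $M\cap\ker\theta$. By Lemma 7.2(4), it kills the kernel of one of the three coordinate maps $M\to G$. This contradicts Theorem 7.1. ∎

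### Well-foundedness

For a compactly generated t.d.l.c.s.c. group $K$, let $\operatorname{Res}_\omega(K)$ be the smallest closed normal subgroup with elementary quotient of finite rank. Reid [R1, §1.2] defines an order on compactly generated open subgroups, in which $H\ll K$ holds if:

* $H\le K$ and $K$ is not compact;
* the image of $H$ in $K/\operatorname{Res}_\omega(K)$ is relatively compact;
* $\operatorname{Res}_\omega(H)$ lies in the kernels of certain topologically simple quotients of $\operatorname{Res}_\omega(K)$.

He asks whether this order is always well-founded when the simple quotients are not required to be compactly generated. In his terminology, the question is whether every t.d.l.c.s.c. group is *[Sim]-well-founded* [R1, §1.4].

**Corollary 8.1.** *The group of Theorem A is not [Sim]-well-founded.*

*Proof.* Let $K$ be a non-elementary compactly generated open subgroup. Then $E=\operatorname{Res}_{\mathscr E}(K)$ is not elementary, and $E\le\operatorname{Res}_\omega(K)$. Let $C\le K$ be compact and open. The open subgroup $EC$ is not elementary, so it contains a non-elementary compactly generated open subgroup $H$.

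The image of $H$ in $K/E$ is compact. So its image in $K/\operatorname{Res}_\omega(K)$ is compact, and $\operatorname{Res}_\omega(H)\le E$.

The group $\operatorname{Res}_{\mathscr E}(\operatorname{Res}_\omega K)$ is normal in $K$ with elementary quotient, so it contains $E$. By Theorem A(3), every topologically simple quotient of $\operatorname{Res}_\omega(K)$ therefore kills $E$. Hence $H\ll K$. Repeating the argument gives an infinite descending chain. ∎

### Universal groups

As noted in [S, §1], unboundedness of the rank answers a question of Gao and Xuan [GX].

**Corollary 8.2.** *No t.d.l.c.s.c. group has every elementary group as a quotient. In particular, there is no surjectively universal t.d.l.c.s.c. group.*

*Proof.* If $Q$ were such a group, then by (E3) and (E4) the countable ordinal $\xi(Q/\operatorname{Res}_{\mathscr E}Q)$ would bound all ranks. This contradicts Theorem B. ∎
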